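\documentclass[11pt]{article}
\usepackage{amsthm,amsmath,amssymb,geometry}
\usepackage[shortlabels]{enumitem}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{claim}[theorem]{Claim}
\theoremstyle{definition}
\newtheorem{ques}[theorem]{Question}

\newcommand{\ex}{\mathrm{ex}}
\newcommand{\Aut}{\mathrm{Aut}}
\newcommand{\lk}{\rightsquigarrow}

\title{On Transcendence and Undecidability of\\ Generalized Tur\'an Densities}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
For graphs $H$ and $F$, the generalized Tur\'an density $\pi(H,F)$ is the limit of $\ex(n,H,F)/n^{v(H)}$. When $H$ is an edge, the Erd\H{o}s--Stone--Simonovits theorem gives a formula for it. We show that nothing of this kind holds in general. There is a fixed graph $H$ such that $\pi(H,F)$ is transcendental for some graph $F$, and such that no algorithm decides from $F$ whether $\pi(H,F)$ equals a certain fixed algebraic number. In particular, the blow-ups of a fixed graph need not be asymptotically extremal. The proof encodes a computation in a layered graph, and uses anchor cliques in the counting graph to replace a finite forbidden family by one graph.
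\end{abstract}

\section{Introduction}

Write $v(G)$ for the number of vertices of a graph $G$. The \emph{generalized Tur\'an number} $\ex(n,H,F)$ is the largest number of copies of $H$ in an $F$-free graph on $n$ vertices, and the \emph{generalized Tur\'an density} is
\[
\pi(H,F):=\lim_{n\to\infty}\frac{\ex(n,H,F)}{n^{v(H)}}.
\]
Alon and Shikhelman~\cite{AS}, who began the systematic study of these numbers, observed that $\pi(H,F)>0$ exactly when no blow-up of $H$ contains $F$. This is the \emph{non-degenerate} case; see the survey of Gerbner and Palmer~\cite{GP}.

In the degenerate case one first asks for the exponent of $\ex(n,H,F)$. Bukh and Conlon~\cite{BC} realized every rational in $(1,2)$ for $H=K_2$ with a finite forbidden family. Hou and Yang~\cite{HY} realized every rational $\alpha\ge1$ with a single forbidden graph and a suitable $H$, and a single forbidden graph is now known to suffice for $H=K_2$ as well~\cite{AB,Conlon}.

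In the non-degenerate case the exponent is $v(H)$, and the problem is to find the constant $\pi(H,F)$. For $H=K_2$ this is done by the Erd\H{o}s--Stone--Simonovits theorem, which extends to all cliques $H$~\cite{AS}. There the extremal construction is a blow-up of a clique. For $\pi(C_5,K_3)$ it is a blow-up of $C_5$~\cite{Grz,HHKNR}. Lidick\'y and Murphy~\cite{LM} conjectured that a blow-up of $K_{r-1}$ is asymptotically extremal whenever $F=K_r$ and $\chi(H)<r$, and Grzesik, Gy\H{o}ri, Salia and Tompkins~\cite{GGST} disproved this. That leaves the basic question of whether some weaker form of the Erd\H{o}s--Stone--Simonovits theorem holds for all $H$.

\begin{ques}\label{q:main}
For given $H$ and $F$, is there always a fixed graph whose blow-ups are asymptotically extremal? Is $\pi(H,F)$ always algebraic? Can it be determined exactly by an algorithm?
\end{ques}

To our knowledge all three parts have remained open. The closest results concern richer settings. For finite families of hypergraphs, Pikhurko~\cite{Pik} realized recursive constructions as extremal ones, and Liu and Pikhurko~\cite{LP} obtained Tur\'an densities of arbitrarily large algebraic degree. Li and Liu~\cite{LL} recently proved that the Tur\'an density problem for a single $r$-uniform hypergraph is undecidable for every $r\ge3$. For graphs, Hatami and Norin~\cite{HN} proved that linear inequalities between homomorphism densities are undecidable, but these inequalities involve many graphs and coefficients of both signs. We answer all parts of Question~\ref{q:main} in the negative, counting one graph and forbidding one graph.

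\begin{theorem}\label{thm:main}
There are a connected graph $H$ and an algebraic number $c^*>0$ with the following properties.
\begin{enumerate}[(i)]
\item For some connected graph $F$, the density $\pi(H,F)$ is transcendental.
\item No algorithm decides, given a connected graph $F$, whether $\pi(H,F)=c^*$.
\end{enumerate}
\end{theorem}

\begin{corollary}\label{cor:blowup}
There are graphs $H$ and $F$ with $\pi(H,F)>0$ such that no graph $G$ has a sequence of $F$-free blow-ups with $n\to\infty$ vertices and $(1-o(1))\ex(n,H,F)$ copies of $H$.
\end{corollary}

Our starting point is the compression idea of Hou and Yang~\cite{HY}: an anchor clique in the counting graph lets one forbidden graph do the work of a finite family. Their forbidden graph is the disjoint union of the family. This does not work for densities, where a host graph avoids the union by avoiding any one member. We keep the anchor cliques and forbid the categorical product of the family instead. The family describes a graph with infinitely many levels of geometrically decreasing size, and the edges between the levels record the run of a Turing machine. Each time the machine gives a signal, the density increases slightly. Very sparse signals then produce a Liouville-type number.

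Section~\ref{sec:lag} restates the problem for weighted graphs. Section~\ref{sec:encode} constructs the layered graphs and $H$, Section~\ref{sec:compress} constructs the forbidden graph, and Section~\ref{sec:density} evaluates the density. Theorem~\ref{thm:main} is deduced in Section~\ref{sec:proof}, and Section~\ref{sec:remarks} contains a remark and a question.

\section{The weighted formulation}\label{sec:lag}

This section fixes notation and collects the known results that we use. We write $J\to G$ if there is a homomorphism from $J$ to $G$. The \emph{product} $J_1\times\dots\times J_s$ has vertex set $V(J_1)\times\dots\times V(J_s)$, and two tuples are adjacent if they are adjacent in every coordinate. A graph is a \emph{core} if all its endomorphisms are automorphisms. Every finite graph has a retract that is a core~\cite{HellN}. We also need the following three theorems.

\begin{theorem}[Bollob\'as~\cite{Bol}]\label{thm:girth}
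There is a constant $\Delta_0$ such that graphs of maximum degree at most $\Delta_0$ and chromatic number at least $5$ can have arbitrarily large girth.
\end{theorem}

\begin{theorem}[Sauer and Spencer~\cite{SS}]\label{thm:pack}
If $G_1$ and $G_2$ have $n$ vertices each and $2\Delta(G_1)\Delta(G_2)<n$, then the complement of $G_2$ contains a copy of $G_1$.
\end{theorem}

\begin{theorem}[Greenwell and Lov\'asz~\cite{GL}]\label{thm:GL}
For $r\ge3$, every proper $r$-colouring of a product of copies of $K_r$ depends on only one coordinate.
\end{theorem}

For nonnegative weights $x$ on $V(G)$, let $x(U)$ be the total weight of a set $U$, and put
\[
P(G,x):=\sum_{\eta:H\to G}\ \prod_{v\in V(H)}x(\eta(v)),
\]
where the sum is over all homomorphisms. The next fact is standard.

\begin{prop}\label{prop:lag}
The number $|\Aut(H)|\,\pi(H,F)$ is the supremum of $P(G,x)$ over all finite graphs $G$ with $F\not\to G$ and all weights $x$ of total $1$.
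\end{prop}

\begin{proof}
If $F\not\to G$, then the blow-up of $G$ with parts of sizes $x(v)n+O(1)$ is $F$-free, and it admits $(P(G,x)+o(1))n^{v(H)}$ embeddings of $H$. Conversely, let $G$ be $F$-free with $n$ vertices. A blow-up of any homomorphic image $F'$ of $F$ contains $F$, so $G$ has $o(n^{v(F')})$ copies of $F'$ by a theorem of Erd\H{o}s~\cite{Erd}. By the removal lemma~\cite{EFR}, deleting $o(n^2)$ edges leaves a graph $G'$ with $F\not\to G'$. This destroys $o(n^{v(H)})$ copies of $H$. Now give $G'$ uniform weights.
\end{proof}

\section{Encoding a computation in a layered graph}\label{sec:encode}

We first describe a computation by a triangular array subject to local rules, and then turn arrays into graphs.

Fix a universal Turing machine $U$ with a one-way infinite tape, whose first step does not move the head. Programs may contain an instruction to \emph{signal}, which $U$ carries out by visiting the first cell in a reserved state. We assume that $U$ spends at least one step on each instruction, and idles forever once the program ends. Encode the tape letters and the pairs (state, letter) by elements of $[q]$, where $q\ge3\Delta_0+3$, and let $Q\subseteq[q]$ encode the pairs with the reserved state. One step of $U$ is given by a function $f$ that computes the new content of a cell from the old contents of that cell and its two neighbours. A missing neighbour is written $\#$.

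An \emph{input} is a word $w=w_1\dots w_\ell$ over $[q]$ describing an initial tape, so $w_1$ includes the initial state. For $j>\ell$ let $w_j$ be the blank. Define $A^w(i,j)$ for $1\le i<j$ by
\[
A^w(j,j+1)=w_j,\qquad
A^w(i,j+1)=f\bigl(A^w(i-1,j),A^w(i,j),A^w(i+1,j)\bigr)\quad(i<j),
\]
where entries with indices $(0,j)$ and $(j,j)$ are read as $\#$. Column $j$ lists the first $j-1$ cells after $j-2$ steps. Put
\[
S(w):=\{j\ge2:A^w(1,j)\in Q\}.
\]
For any $S\subseteq\{2,3,\dots\}$, the \emph{mark sequence} $(\beta_j)$ of $S$ has $\beta_1=2$, $\beta_j=1$ for $j\in S$, and $\beta_j=0$ otherwise.

An \emph{array} $A$ consists of \emph{levels} $1,\dots,n$, \emph{entries} $A(i,j)\in[q]$ for $i<j$, \emph{marks} $b_i\in\{0,1,2\}$, and a set of pairs $i<j$ called \emph{links} and written $i\lk j$. It is \emph{legal} for $w$ if the following rules hold.
\begin{enumerate}[(\text{A}1)]
\item If $i\lk j$, then $j=i+1$. If $b_i=2$, then $i=1$.
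\item If $b_1=2$ and $b_j=1$, then $A(1,j)\in Q$.
\item If $i<j$, $i\lk i+1$, $j\lk j+1$, and either $b_i=2$ or $i-1\lk i$, then
\[
A(i,j+1)=f\bigl(A(i-1,j),A(i,j),A(i+1,j)\bigr).
\]
\item If $j\lk j+1$, and either $j>\ell$, or $b_1=2$ and $1\lk2\lk\dots\lk j$, then $A(j,j+1)=w_j$.
\end{enumerate}
We make $A^w$ an infinite array by linking all consecutive levels and using the mark sequence $(\beta_j)$ of $S(w)$. Its finite initial segments are legal. Say that an array $A'$ \emph{extends $A$ on} a set $I$ of levels if some increasing map from $I$ to the levels of $A'$ preserves entries, sends links to links, and preserves nonzero marks.

\begin{lemma}\label{lem:array}
\begin{enumerate}[(i)]
\item Deleting levels from a legal array leaves a legal array.
\item If $A$ is illegal, then there is a set $I$ of at most $\ell+5$ levels such that every array extending $A$ on $I$ is illegal.
\item If $A$ is legal, $b_1=2$ and $1\lk2\lk\dots\lk r$, then $b_j\in\{0,\beta_j\}$ for all $j\le r$.
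\end{enumerate}
\end{lemma}

\begin{proof}
By (A1), linked levels are consecutive and a level with mark $2$ is the first. Hence a premise that holds after deleting levels held before, with the same conclusion. This gives (i).

For (ii), a violation of (A1) is witnessed by at most three levels. Otherwise let $I$ consist of the levels named in the violated rule, together with $\ell$ earlier levels in the case $j>\ell$ of (A4). The premises use only links and nonzero marks, so an extension either violates (A1) or inherits the violation.

For (iii), rules (A3) and (A4) give $A(i,j)=A^w(i,j)$ for $i<j\le r$, by induction on $j$. Now apply (A1) and (A2).
\end{proof}

We next build the graph that forms one level. Put
\[
C:=\{-3,-2,\dots,q\},\quad k:=|C|=q+4,\quad C_0:=\{0\},\quad C_1:=\{0,-1\},\quad C_2:=\{0,-2,-3\}.
\]
Take a connected graph $B$ from Theorem~\ref{thm:girth} whose girth is large in terms of $q$. Extend each edge of $B$ to a $K_4$ using two new vertices, and let $R_0$ be a core retract of the resulting graph. Any two copies of $K_4$ share at most one vertex. The retraction maps the $K_4$ containing an edge of $R_0$ to a $K_4$ containing the same edge, hence to itself. So $R_0$ is connected and each of its edges lies in a $K_4$ of $R_0$. These are our anchor cliques. The maximum degree of $R_0$ is at most $3\Delta_0$. Since $R_0$ is not $4$-colourable, it contains a cycle of $B$, so it is as large as we wish.

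Call two vertices or edges of $R_0$ \emph{far} if their distance is at least $3$. Each edge is far from all but a bounded number of edges. By Theorem~\ref{thm:pack}, there is a tree $\tau$ on the vertex set $E(R_0)$ in which adjacent elements are far, and which consists of three paths of distinct lengths joined at a common end. Thus $\tau$ has no nontrivial automorphism. For each edge $ee'$ of $\tau$, add to $R_0$ a new vertex $t$, called a \emph{tag}, with neighbourhood $X_t:=e\cup e'$. Call the resulting graph $R$, and single out two tags $s$ and $p$.

Since $R_0$ is large and has bounded degree, we can greedily choose $2k$ pairwise far vertices of $R_0$, no two of them in the same $X_t$. Call them \emph{witnesses}, and split them into pairs $W_c$ for $c\in C$. As $q\ge3\Delta_0+3$, we can also greedily choose a proper colouring $\kappa:V(R_0)\to[q]$ in which the two vertices of each $W_c$ get distinct colours, both different from $c$.

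Let $N$ be a large integer, to be fixed in Section~\ref{sec:density}. Let $H^\circ$ be obtained from $R$ by replacing $p$ with $N$ twins, that is, with $N$ vertices having neighbourhood $X_p$. The counting graph $H$ is obtained from $H^\circ$ by adding, for each $c\in C$, one vertex with neighbourhood $W_c$. It is connected and does not depend on $w$. Put
\[
m:=v(H^\circ),\qquad d:=v(H)=m+k.
\]

For an array $A$, define a graph $T(A)$ as follows. Each level is a copy of $R$ in which $p$ is replaced by $k$ twins $p_c$, $c\in C$. For $i<j$, each vertex $v$ of level $j$ receives one or more \emph{colours at $i$}:
\begin{itemize}
\item a vertex $v$ of $R_0$ has colour $\kappa(v)$, and the tag $s$ has colour $A(i,j)$;
\item if $i\lk j$, then $p_0$ has all the colours in $C_{b_i}$, and $p_c$ has colour $c$ for $c\ne0$;
\item every other vertex has colour $1$.
\end{itemize}
Whenever $v$ has colour $c$ at $i$, join $v$ to both vertices of $W_c$ in level $i$. The \emph{role} of a vertex of $H^\circ$ or $T(A)$ is the vertex of $R$ from which it arises.

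\begin{prop}\label{prop:T}
For every array $A$, the following hold.
\begin{enumerate}[(i)]
\item Every $K_4$ in $T(A)$ lies in the copy of $R_0$ of one level.
\item Every homomorphism $H^\circ\to T(A)$ maps into one level and preserves roles.
\item The common neighbours of the pair $W_c$ of level $i$ are exactly the vertices of later levels that have colour $c$ at $i$.
\end{enumerate}
\end{prop}

\begin{proof}
The earlier end of an edge between two levels is a witness. So no two tags of $T(A)$ are adjacent, and the neighbours of a vertex in a given earlier level form an independent set. Also, $\kappa$ properly colours all non-tag vertices of $T(A)$, because $\kappa$ avoids $c$ on $W_c$.

A $K_4$ inside one level contains no tag, since $X_t$ is triangle-free. Suppose that a $K_4$ meets several levels, the first being $i$. Then it has exactly one vertex in level $i$, which lies in some $W_c$. Its other three vertices have colour $c$ at $i$. Two of them are not tags, so they are adjacent and have the same value of $\kappa$, a contradiction. This proves (i).

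For (ii), recall that $R_0$ is a connected union of copies of $K_4$. By (i), it is mapped into the copy of $R_0$ of some level $i$, and hence by an automorphism $\sigma$. The image of a tag $t$ is adjacent to all of $\sigma(X_t)$, which consists of two far edges. This image is therefore not in $R_0$ in level $i$. It is not in another level either, since a vertex of another level has an independent neighbourhood in this copy of $R_0$. So it is a tag $t'$ of level $i$, and $\sigma(X_t)=X_{t'}$. It follows that $\sigma$ induces an automorphism of $\tau$. Hence $\sigma$ fixes every edge of $R_0$, so it is the identity, and $t'$ has role $t$.

For (iii), the two vertices of $W_c$ have no common neighbour in their own level, by the choice of the witnesses. They have none in an earlier level, since their values of $\kappa$ differ.
\end{proof}

\section{Compressing the forbidden family to a product}\label{sec:compress}

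The aim of this section is to express, by one forbidden graph, that all small pieces of a host graph map to legal layered graphs. Call a graph \emph{anchored} if it is connected, contains a $K_4$, and each of its edges has an end that lies in a $K_4$. The argument below adapts the one used by Duffus, Sands and Woodrow~\cite{DSW} and by Welzl~\cite{Wel} for colourings of products of connected graphs containing cliques.

\begin{theorem}\label{thm:product}
Let $T$ be a graph in which any two copies of $K_4$ share at most one vertex, and let $J_1,\dots,J_s$ be anchored graphs. If $J_1\times\dots\times J_s\to T$, then $J_i\to T$ for some $i$.
\end{theorem}

\begin{proof}
We may assume $s\ge2$. First consider a homomorphism $K_4^s\to T$. Each $s$-tuple of permutations of $[4]$ defines a $K_4$ in $K_4^s$, and these cliques cover all vertices. Changing one permutation by a transposition keeps two vertices of the clique, and so does not change its image in $T$. Hence the whole image is one $K_4$. By Theorem~\ref{thm:GL}, the homomorphism depends on only one coordinate.

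Now let $\psi:J_1\times\dots\times J_s\to T$, and fix a copy $Q_i$ of $K_4$ in each $J_i$. We may assume that on $Q_1\times\dots\times Q_s$ the map $\psi$ depends only on the first coordinate. Put $K:=Q_2\times\dots\times Q_s$, and for $v\in V(J_1)$ define $\psi_v:V(K)\to V(T)$ by $\psi_v(y)=\psi(v,y)$. Call $\psi_v$ a \emph{projection} if it is a coordinate map followed by a bijection onto a $K_4$ of $T$. By the first paragraph, if $v$ lies in a $K_4$ of $J_1$, then $\psi_v$ is constant or a projection.

Suppose that $\psi_v$ is a projection and $vv'\in E(J_1)$. For each $y$, the vertex $\psi_{v'}(y)$ is adjacent to $\psi_v(y')$ for all neighbours $y'$ of $y$. These are three vertices of a $K_4$ whose fourth vertex is $\psi_v(y)$. The assumption on $T$ gives $\psi_{v'}(y)=\psi_v(y)$. Since $J_1$ is connected, all the maps $\psi_v$ would be projections, although they are constant for $v\in Q_1$. Therefore $\psi_v$ is constant whenever $v$ lies in a $K_4$.

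Fix an edge $yy'$ of $K$. If $vv'\in E(J_1)$ and $v$ lies in a $K_4$, then $\psi_v(y)=\psi_v(y')$ is adjacent to $\psi_{v'}(y)$. Thus $v\mapsto\psi_v(y)$ is a homomorphism $J_1\to T$.
\end{proof}

For an input $w$ of length $\ell$, put $L:=10(\ell+5)^2$. Let $\mathcal F_w$ consist of all anchored graphs with at most $Ld$ vertices that have no homomorphism to $T(A)$ for any legal array $A$. This family is finite up to isomorphism and contains $K_5$. Let $F_w$ be the product of its members.

\begin{corollary}\label{cor:F}
The graph $F_w$ is connected and can be computed from $w$. Moreover:
\begin{enumerate}[(i)]
\item $F_w\not\to T(A)$ for every legal array $A$;
\item if $F_w\not\to G$, then every anchored subgraph of $G$ with at most $Ld$ vertices has a homomorphism to $T(A)$ for some legal array $A$.
\end{enumerate}
\end{corollary}

\begin{proof}
A product of connected non-bipartite graphs is connected. Deleting levels of $T(A)$ corresponds to deleting levels of $A$. So by Lemma~\ref{lem:array}(i), membership in $\mathcal F_w$ can be tested using arrays with at most $Ld$ levels. Part (i) follows from Proposition~\ref{prop:T}(i) and Theorem~\ref{thm:product}. Part (ii) holds because $F_w$ maps to each of its factors.
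\end{proof}

\section{Evaluating the density}\label{sec:density}

We now determine $\pi(H,F_w)$ exactly. Put
\[
\zeta:=\frac1{2k},\qquad \gamma:=\frac{N^N}{m^mk^k}\le1,\qquad a:=\frac{N^N}{d^d},\qquad \theta_b:=(b+1)^{b+1}.
\]
Thus $(\theta_0,\theta_1,\theta_2)=(1,4,27)$. The maximum of $\gamma(1-u)^mu^k$ on $[0,1]$ is $a$, attained at $u=k/d$. Since $d-N$ does not depend on $N$, the number $a$ tends to $0$ only polynomially in $N$. We can therefore fix $N$ so that
\begin{equation}\label{eq:N}
\frac kd\le\zeta,\quad (1-\zeta)\frac Nm\ge1-\frac1k,\quad 27(1-\zeta)^{m-1}\le\frac a2,\quad \zeta^d\le(1-\zeta)^d\le\frac1{30},\quad a\le\frac1{28}.
\end{equation}
For $b\in\{0,1,2\}$ and $\lambda\in[0,28a]$, define
\[
\varphi_b(\lambda):=\max_{0\le u\le\zeta}\bigl(\theta_b\gamma(1-u)^mu^k+\lambda u^d\bigr).
\]
This map takes values in $[\theta_ba,28a]$ and has Lipschitz constant at most $\zeta^d$. Hence, for a set $S$ with mark sequence $(\beta_i)$, there is a unique sequence in $[0,28a]$ with
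\begin{equation}\label{eq:rec}
\lambda_i=\varphi_{\beta_i}(\lambda_{i+1})\qquad(i\ge1).
\end{equation}
Put $\Lambda(S):=\lambda_1$.

\begin{theorem}\label{thm:density}
For every input $w$, we have $|\Aut(H)|\,\pi(H,F_w)=\Lambda(S(w))$.
\end{theorem}

\begin{proof}
Let $(\beta_i)$ and $(\lambda_i)$ be the sequences belonging to $S(w)$. We use Proposition~\ref{prop:lag} for both bounds.

\medskip\noindent\emph{Lower bound.}
Let $u_i$ attain the maximum in \eqref{eq:rec}, and put $Y_1:=1$, $Y_{i+1}:=u_iY_i$ and $y_i:=Y_i-Y_{i+1}$. In level $i$ of the infinite graph $T(A^w)$, give weight $y_i/m$ to each vertex whose role is not $p$, and total weight $Ny_i/m$ to the twins $p_c$. The levels after $i$ then have total weight $Y_{i+1}$.

It remains to divide the weight among the twins. In level $1$ do this arbitrarily. By \eqref{eq:N}, the twins of level $i+1$ have total weight at least $(1-1/k)Y_{i+1}$. So the other vertices after level $i$ have total weight at most $Y_{i+1}/k$. Each of them has one colour at $i$, which lies in $[q]$. Let $z_c$ be the weight of those with colour $c$; it does not depend on how any twins are weighted. In level $i+1$, put
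\[
x(p_0):=(\beta_i+1)\frac{Y_{i+1}}k,\qquad
x(p_c):=\begin{cases}0&\text{if }c\in C_{\beta_i}\setminus\{0\},\\ Y_{i+1}/k-z_c&\text{if }c\notin C_{\beta_i}.\end{cases}
\]
These weights are nonnegative and have the required sum. Now each of the $\beta_i+1$ colours in $C_{\beta_i}$ has weight $(\beta_i+1)Y_{i+1}/k$ at $i$, and every other colour has weight $Y_{i+1}/k$. So the homomorphisms from $H$ that send $H^\circ$ to level $i$ contribute
\[
\theta_{\beta_i}\gamma\,y_i^mY_{i+1}^k=\lambda_iY_i^d-\lambda_{i+1}Y_{i+1}^d .
\]
These terms sum to $\lambda_1$. Passing to long initial segments of $A^w$ and using Corollary~\ref{cor:F}(i) gives the lower bound.

\medskip\noindent\emph{Upper bound.}
Let $G$ be a finite graph with $F_w\not\to G$. A \emph{head} is a homomorphism $h:H^\circ\to G$. Put $x^h:=\prod_{v\in V(H^\circ)}x(h(v))$, and let $N_c(h)$ be the common neighbourhood of $h(W_c)$. Then
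\[
P(G,x)=\sum_hx^h\prod_{c\in C}x(N_c(h)).
\]

A \emph{fragment} is a connected subgraph of $G$ formed by the images of at most $L$ heads and by at most $L$ attachments. An \emph{attachment} is a vertex $v\in N_c(h)$, for one of these heads $h$, together with its two edges to $h(W_c)$. Every fragment is anchored. By Corollary~\ref{cor:F}(ii), it has a homomorphism $g$ to $T(A')$ for some legal array $A'$. Proposition~\ref{prop:T} gives two facts that we use repeatedly.
\begin{enumerate}[(\text{F}1)]
\item The map $g$ sends each head of the fragment into one level, preserving roles. In particular, heads that share a vertex go to the same level.
\item For an attachment $v\in N_c(h)$, the vertex $g(v)$ lies in a later level than $h$ and has colour $c$ at the level of $h$.
\end{enumerate}

By (F1), a vertex in the image of a head has a well-defined role. Call it a \emph{marker} if its role is $s$. Every head has exactly one marker. By (F2), this marker lies in none of the sets $N_c(h)$ of that head, and no marker lies in a set $N_c(h)$ with $c\le0$. Also by (F2), if $N_c(h)$ meets $N_{c'}(h)$ with $c\ne c'$, then $\{c,c'\}$ is contained in $C_1$ or in $C_2$. In particular $N_1(h),\dots,N_q(h)$ are disjoint. Writing $N_+(h)$ for their union, the AM--GM inequality gives
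\[
P(G,x)\le P^*(x):=\sum_hx^h\Bigl(\frac{x(N_+(h))}q\Bigr)^q\prod_{c\le0}x(N_c(h)).
\]
Choose weights $x$ of total $1$ that maximize $P^*$ and, subject to this, have the smallest support. Delete the vertices of weight $0$ from $G$. From now on heads, roles and markers refer to this smaller graph. It suffices to show that $P^*(x)\le\lambda_1$.

For markers $u$ and $v$, write $u\prec v$ if $v\in N_+(h)$ for some head $h$ with marker $u$. The first claim is a variant of the pair-covering argument for Lagrangians; compare~\cite{FR,Mub}.

\begin{claim}\label{clm:order}
The relation $\prec$ is a linear order on the markers.
\end{claim}

\begin{proof}
Suppose that distinct markers $u$ and $v$ are incomparable. Add $\varepsilon$ to $x(u)$ and subtract it from $x(v)$. If a head has marker $u$ or $v$, then its term in $P^*$ is affine in $\varepsilon$. For any other head $h$, only $x(N_+(h))$ can change. This is a nonnegative affine function of $\varepsilon$, so its $q$th power is convex. Hence $P^*$ is convex on $-x(u)\le\varepsilon\le x(v)$, and an endpoint gives a maximizer with smaller support. This is a contradiction.

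So any two markers are comparable. By (F1) and (F2), $\prec$ has no cycle of length at most $3$, and the claim follows.
\end{proof}

Let $u_1\prec\dots\prec u_n$ be the markers, where we may assume $n\ge1$. A head has \emph{level} $i$ if its marker is $u_i$. Let $V_i$ be the union of the images of the heads of level $i$, and let $V_\infty$ consist of all remaining vertices. Any few heads form a fragment once we add the heads and attachments that show the order of their markers. In such a fragment, $g$ respects the order of the levels. Therefore the sets $V_i$ are disjoint, and for a head $h$ of level $i$,
\begin{equation}\label{eq:later}
N_c(h)\subseteq V_{i+1}\cup\dots\cup V_n\cup V_\infty\qquad(c\in C).
\end{equation}

Define an array $A$ with $n$ levels. For $i<j$, let $A(i,j)$ be a colour $c\in[q]$ such that $u_j\in N_c(h)$ for some head $h$ of level $i$. Put $i\lk j$ if $N_0(h)$ meets $V_j$ for some head $h$ of level $i$. For $b\in\{1,2\}$, put $b_i=b$ if, for some head $h$ of level $i$, two of the sets $N_c(h)$ with $c\in C_b$ meet. By (F2), such an intersection forces mark $b$ on the corresponding level of $A'$, so it cannot occur for both values of $b$. If it occurs for neither, put $b_i=0$.

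\begin{claim}\label{clm:legal}
The array $A$ is legal.
\end{claim}

\begin{proof}
Let $I$ be a set of at most $\ell+5$ levels. Take one head of each level in $I$. Add the heads and attachments that define the entries, links and nonzero marks on $I$; for a link $i\lk j$, include a head of level $j$ through the attached vertex. The result is a fragment. By (F1) and (F2), the legal array $A'$ obtained from it extends $A$ on $I$. Now apply Lemma~\ref{lem:array}(ii).
\end{proof}

Let $E_i$ be the contribution to $P^*(x)$ of the heads of level $i$, and put
\[
Y_i:=x(V_i\cup\dots\cup V_n\cup V_\infty)\qquad(1\le i\le n+1).
\]
Call level $i$ \emph{heavy} if $Y_{i+1}\le\zeta Y_i$, and \emph{light} otherwise.

\begin{claim}\label{clm:bounds}
With $A$ fixed, the following hold for arbitrary nonnegative weights $x$ on $G$.
\begin{enumerate}[(i)]
\item $E_i\le\theta_{b_i}\gamma(Y_i-Y_{i+1})^mY_{i+1}^k\le\theta_{b_i}aY_i^d$.
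\item If $x(N_0(h))\le\zeta Y_{i+1}$ for all heads $h$ of level $i$, then $E_i\le\frac56\theta_{b_i}aY_i^d$.
\item If level $i$ is light, then $E_i\le\frac a2(Y_i^d-Y_{i+1}^d)$.
\item If level $i$ is light or $b_i\ne2$, then $E_i\le5a(Y_i^d-Y_{i+1}^d)$.
\end{enumerate}
\end{claim}

\begin{proof}
The roles partition $V_i$. The role $p$ occurs $N$ times in $H^\circ$, and every other role occurs once. By the weighted AM--GM inequality, the sum of $x^h$ over the heads of level $i$ is at most $N^N\bigl((Y_i-Y_{i+1})/m\bigr)^m$.

Fix such a head $h$ and write $b=b_i$. Consider the following $k$ numbers: $x(N_c(h))/(b+1)$ for $c\in C_b$, then $x(N_c(h))$ for the other $c\le0$, and finally $q$ copies of $x(N_+(h))/q$. Two sets $N_c(h)$ can meet only if both indices lie in $C_b$. By \eqref{eq:later}, the $k$ numbers therefore have sum at most $Y_{i+1}$, and product at most $(Y_{i+1}/k)^k$. The term of $h$ in $P^*$ is $\theta_bx^h$ times this product, which proves (i). Under the assumption of (ii), one of the numbers is at most $Y_{i+1}/(2k)$. The bound on the product then improves by the factor
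\[
\frac12\Bigl(1+\frac1{2(k-1)}\Bigr)^{k-1}\le\frac{\sqrt e}2<\frac56 .
\]

If level $i$ is light, then (i) and \eqref{eq:N} give
\[
E_i\le27(1-\zeta)^{m-1}(Y_i-Y_{i+1})Y_i^{d-1}\le\tfrac a2(Y_i^d-Y_{i+1}^d).
\]
If it is heavy and $b_i\ne2$, then $E_i\le4aY_i^d$ and $Y_{i+1}^d\le Y_i^d/30$. This proves (iii) and (iv).
\end{proof}

Only level $1$ can have mark $2$. So Claim~\ref{clm:bounds}(iv) telescopes to give, for arbitrary nonnegative weights,
\begin{equation}\label{eq:crude}
\sum_{i\ge j}E_i\le5aY_j^d\qquad(2\le j\le n+1).
\end{equation}
We return to the maximizer $x$, for which $Y_1=1$. If level $1$ is light or $b_1\ne2$, then the same telescoping gives $P^*(x)\le5a\le\lambda_1$.

Otherwise, let $r$ be largest such that levels $1,\dots,r$ are heavy and $1\lk2\lk\dots\lk r$. By Claim~\ref{clm:legal} and Lemma~\ref{lem:array}(iii), we have $\theta_{b_i}\le\theta_{\beta_i}$ for $i\le r$. Claim~\ref{clm:bounds}(i) and \eqref{eq:rec} then give
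\begin{equation}\label{eq:step}
E_i+\lambda_{i+1}Y_{i+1}^d\le\lambda_iY_i^d\qquad(i\le r).
\end{equation}
It thus suffices to prove that
\begin{equation}\label{eq:goal}
\sum_{i\ge r}E_i\le\lambda_rY_r^d.
\end{equation}
Let $D$ be the union of the sets $N_0(h)$ over the heads $h$ of level $r$.

Suppose first that $x(D)\le\zeta Y_{r+1}$. Since level $r$ is heavy, Claim~\ref{clm:bounds}(ii) and \eqref{eq:crude} give
\[
\sum_{i\ge r}E_i\le\bigl(\tfrac56\theta_{\beta_r}a+5a\zeta^d\bigr)Y_r^d\le\theta_{\beta_r}aY_r^d\le\lambda_rY_r^d .
\]

Suppose now that $x(D)>\zeta Y_{r+1}$. Let $v\in N_0(h)$ with $h$ of level $r$, and let $h'$ be a head of level greater than $r$. In a fragment containing these, $g(v)$ has colour $0$ at the level of $h$. By (A1), it lies in the very next level of $A'$, which is no later than the level of $h'$. Hence (F2) shows that $v$ lies in none of the sets $N_c(h')$. Moreover, $v$ can lie in the image of $h'$ only if $r\lk r+1$ and $h'$ has level $r+1$.

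Put $j:=r+2$ if $r\lk r+1$, and $j:=r+1$ otherwise. By the last paragraph, setting the weights on $D$ to zero does not change $E_i$ for $i\ge j$. Applying \eqref{eq:crude} to these new weights gives
\[
\sum_{i\ge j}E_i\le5a\bigl(Y_{r+1}-x(D)\bigr)^d\le5a(1-\zeta)^dY_{r+1}^d\le\tfrac a2Y_{r+1}^d .
\]
If $r\lk r+1$, then level $r+1$ is light by the choice of $r$, so $E_{r+1}\le\frac a2Y_{r+1}^d$. In both cases
\[
\sum_{i>r}E_i\le aY_{r+1}^d\le\lambda_{r+1}Y_{r+1}^d,
\]
and \eqref{eq:goal} follows from \eqref{eq:step}.
\end{proof}

\section{Proof of the main theorem}\label{sec:proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
We need three properties of $\Lambda$.

First, $\Lambda$ is strictly increasing under inclusion. Indeed, the maximum defining $\varphi_b(\lambda)$ is attained at some $u$ with $0<u<1$. So $\varphi_b(\lambda)$ is strictly increasing in both $b$ and $\lambda$.

Second, suppose that $S$ and $S'$ agree below an integer $j\ge2$. Then \eqref{eq:rec} and \eqref{eq:N} give
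\begin{equation}\label{eq:cont}
|\Lambda(S)-\Lambda(S')|\le28a\,\zeta^{d(j-1)}\le2^{-j}.
\end{equation}

Third, if $S$ is finite, then $\lambda_i$ is the unique fixed point of $\varphi_0$ for all $i$ beyond the last nonzero mark. So $\Lambda(S)$ is defined by a first-order formula over the ordered field of real numbers, with rational coefficients. By Tarski's theorem~\cite{Tar}, it is algebraic and can be computed exactly from $S$.

Put $c^*:=\Lambda(\emptyset)/|\Aut(H)|$, a positive algebraic number. By Theorem~\ref{thm:density} and the first property, $\pi(H,F_w)=c^*$ if and only if $U$ never signals on input $w$. A program can run any given machine and signal if it halts. Since $F_w$ is computable from $w$, an algorithm as in (ii) would solve the halting problem. This proves (ii).

For (i), let $\xi_1,\xi_2,\dots$ be an effective enumeration of the real algebraic numbers. By the third property, there is a computable function $\rho:\mathbb N\to\mathbb N$ such that, for all $S\subseteq\{2,\dots,n\}$ and $j\le n$,
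\begin{equation}\label{eq:rho}
\Lambda(S)=\xi_j\qquad\text{or}\qquad|\Lambda(S)-\xi_j|>2^{-\rho(n)}.
\end{equation}
By Kleene's recursion theorem, there is a program that knows its own input word $w$ and repeats the following forever. It signals. It then silently simulates $U$ on $w$ up to that signal, and so learns the corresponding element $s$ of $S(w)$. Finally it computes $\rho(s)$ and waits for $\rho(s)$ instructions. For this input, $S(w)=\{s_1<s_2<\cdots\}$ is infinite and $s_{i+1}\ge\rho(s_i)$ for all $i$.

Suppose that $\Lambda(S(w))=\xi_j$. Choose $i$ with $s_i\ge j$, and put $S:=\{s_1,\dots,s_i\}$. By the first property and \eqref{eq:cont},
\[
0<\xi_j-\Lambda(S)\le2^{-s_{i+1}}\le2^{-\rho(s_i)},
\]
which contradicts \eqref{eq:rho}. So $\Lambda(S(w))$ is transcendental, and by Theorem~\ref{thm:density} so is $\pi(H,F_w)$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:blowup}]
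Take $H$ and $F$ from Theorem~\ref{thm:main}(i), and suppose that $G$ has such blow-ups. Along a subsequence, the relative sizes of the parts converge to weights $x$. Let $G'$ be induced by the support of $x$. Its parts grow without bound, so $F\not\to G'$, and $P(G',x)=|\Aut(H)|\,\pi(H,F)$. By Proposition~\ref{prop:lag}, this is the maximum of the integer polynomial $P(G',\cdot)$ on a simplex. By Tarski's theorem it is algebraic, a contradiction.
\end{proof}

\section{Concluding remarks}\label{sec:remarks}

We have shown that generalized Tur\'an densities can be transcendental and cannot be determined exactly, even for one fixed counting graph and a single forbidden graph. They can always be approximated. The ratios $\ex(n,H,F)/\bigl(v(H)!\binom n{v(H)}\bigr)$ decrease to $\pi(H,F)$, while Proposition~\ref{prop:lag} gives a computable sequence increasing to it. So the undecidability in Theorem~\ref{thm:main}(ii) has to concern exact equality.

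Our forbidden graphs are very large, and they carry the rules of the computation. The method says nothing about the case in which $F$ is a clique and only $H$ may vary.

\begin{ques}
Is $\pi(H,K_3)$ algebraic for every graph $H$, and can it be determined exactly from $H$ by an algorithm?
\end{ques}

\end{document}
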